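\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{basicsetup}[theorem]{Basic Setup}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbb N}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}\newcommand{\cF}{\mathcal F}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}\newcommand{\fm}{\mathfrak m}\newcommand{\one}{\mathbf 1}
\newcommand{\Proj}{\operatorname{Proj}}\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Int}{\operatorname{Int}}\newcommand{\Lk}{\operatorname{Lk}}
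\newcommand{\Gr}{\operatorname{Gr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddiv}{\operatorname{div}}\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{The K\"ahler cone of an intrinsic mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

In \cite{GS}, Gross and Siebert attach a mirror family to every maximally unipotent degeneration of Calabi--Yau manifolds, using punctured Gromov--Witten invariants as the structure constants of its homogeneous coordinate ring. They leave open whether this family behaves as a mirror should. In its classical form \cite{Mo}, that question has two halves. Let $X$ be a Calabi--Yau $n$-fold near a large complex structure limit, and let $\check X$ be its mirror.
\begin{enumerate}
\item The K\"ahler parameters of $X$ should be the complex parameters of $\check X$.
\item The complex parameters of $X$ should be the K\"ahler parameters of $\check X$. The monodromy logarithms $N_1,\dots,N_r$, with $r=h^{n-1,1}(X)$, should correspond to independent nef line bundles on $\check X$. Their intersection numbers should be the classical Yukawa couplings of $X$. Faces of the cone they span should correspond to contractions and fibrations of $\check X$.
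\end{enumerate}
The parameters in (1) are built into the construction, whose base is the completed ring of curve classes. Nothing in the construction displays (2). Its input is a degeneration over a curve, and its output comes with a single line bundle.

In this paper we construct the line bundles and the morphisms predicted by (2), in every dimension. We assume neither that the degeneration has a smooth minimal model nor that the mirror is non-singular. For a semistable degeneration over a base of dimension $r$, we show that all the one-parameter degenerations pointing into the interior of the monodromy cone have \emph{the same} intrinsic mirror. Only the polarization changes, and it depends linearly on the direction. The resulting line bundles $L_1,\dots,L_r$ are globally generated, and their intersection form is the Yukawa coupling. At a large complex structure limit this gives
\[
\rho(\check X)\ \ge\ h^{n-1,1}(X),
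\]
where $\rho$ is the Picard number. Each face of the cone gives a morphism from $\check X$ onto the intrinsic mirror of the corresponding less degenerate limit. For a Tyurin degeneration this is a fibration over $\PP^1$, as conjectured by Doran, Harder and Thompson \cite{DHT}. For a face that is still maximally unipotent it is a modification. This is the partial resolution of a mirror by further degeneration that is suggested in \cite[Constr.~1.21]{GS}.

The method is to apply the associativity theorem of \cite{GS} to the total space of the whole $r$-parameter family. This is possible because that theorem allows $K+D$ to be any effective divisor supported on $D$. The resulting ring is graded by $\NN^r$ and plays the role of a Cox ring for the mirror.

These results fall short of (2) in two respects. We prove an inequality for the Picard number, and not the predicted equality. In the Tyurin case, we show that the fibres and the mirror of the double locus are deformations of one polarized scheme, but we do not show that they are isomorphic. We also make no claim about the singularities of $\check X$.

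Precise statements are in \S\ref{sec:statements}. In \S\ref{sec:review} we recall the results we use. We construct the line bundles in \S\ref{sec:bundles}, and compare with one-parameter degenerations in \S\ref{sec:slices}. Intersection numbers are computed in \S\ref{sec:intersection}, and faces are treated in \S\ref{sec:faces}.

Finally, we mention earlier work. Prediction (2) is due to Morrison \cite{Mo}; for K3 surfaces see Dolgachev \cite{Do}. For toric degenerations, polarizations of the mirror come from the discrete Legendre transform, and the exchange of Hodge numbers is known under simplicity hypotheses \cite{GS06,GS10}. The closest results on fibrations are those of Barrott and Doran \cite{BD}, who also work with toric degenerations, and of Kanazawa \cite{Ka} for elliptic curves. The principle that a family over a torus is mirror to a Cox ring appears for cluster varieties in \cite{GHK}. Our comparison with one-parameter families depends on Johnston's birational invariance theorem \cite{Jo}.

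\medskip
\emph{Notation:} We work over $\CC$. The standard basis of $\ZZ^r$ is $e_1,\dots,e_r$, and $\one=\sum e_j$. A vector $\lambda$ is \emph{positive} if all $\lambda_j>0$, and its \emph{support} is $\{j\mid\lambda_j\neq0\}$. For an $\NN^r$-graded ring $R$ we write $R^{(\lambda)}=\bigoplus_{k\ge0}R_{k\lambda}$. A \emph{stratum} of a simple normal crossings divisor is a connected component of an intersection of its components.

\section{The construction and the main theorems}\label{sec:statements}

\subsection{Degenerations with several parameters}

\begin{basicsetup}\label{setup1}
Let $S$ be a smooth affine variety with \'etale coordinates $t_1,\dots,t_r$, whose only common zero is a point $s_0$. Put $\Delta_j=\{t_j=0\}$, $\Delta=\sum\Delta_j$ and $\Delta_J=\bigcap_{j\in J}\Delta_j$.

Let $f:\cX\to S$ be projective, with $\cX$ smooth and $D=f^{-1}(\Delta)$ a simple normal crossings divisor. We assume that $f$ is \emph{semistable}. This means that near each $x\in\cX$ the functions $t_j-t_j(f(x))$ are products of disjoint sets of analytic coordinates, with only one factor when $t_j(f(x))\neq0$. We assume that the fibres over $S\setminus\Delta$ are connected, of dimension $n$, with trivial canonical bundle. We do not assume that $f$ is relatively minimal.

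Each stratum of $D$ is flat with reduced fibres over some $\Delta_J$, so its Stein factorization over $\Delta_J$ is \'etale. After replacing $S$ by an \'etale neighbourhood of $s_0$, we may therefore assume that each $\Delta_J$ is connected and that \emph{every stratum has connected fibres over its image $\Delta_J$}. The sheaf $f_*\omega_{\cX/S}$ is reflexive of rank one, so we may also assume that it is generated by a section $\Omega$.
\end{basicsetup}

\begin{basicsetup}\label{setup2}
The divisor of $\Omega$ has the form $E=\sum a_iD_i$, where the $D_i$ are the components of $D$ and $a_i\ge0$. Call $D_i$ \emph{good} if $a_i=0$. Since $\Omega$ is a generator, there is a good component over each $\Delta_j$. The \emph{skeleton} $B$ is the subcomplex of the dual cone complex of $D$ formed by the cones all of whose rays are good.

There is a piecewise linear map $\deg:B\to\RR_{\ge0}^r$. It sends the generator of the ray of $D_i$ to $e_j$ when $D_i$ lies over $\Delta_j$. Put $B_\lambda=\deg^{-1}(\lambda)$. This is compact, so its set $B_\lambda(\ZZ)$ of integral points is finite.

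A cone $\sigma$ is \emph{full} if it has a ray of each degree $e_j$. If it has $k_j+1$ rays of degree $e_j$, then for positive $\lambda$ the cell $\sigma\cap B_\lambda$ is a product of simplices of dimensions $k_1,\dots,k_r$. We say that $f$ is \emph{maximal} if $B$ has a cone of dimension $n+r$.
\end{basicsetup}

\begin{example}\label{ex1}
Our running example is the family of threefolds in $\PP^5$ given by
\[
x_0x_1=t_1h_2,\qquad x_2x_3x_4x_5=t_2h_4,
\]
with $h_d$ a general form of degree $d$. Blow up, one after another, the divisors $\{x_i=t_1=0\}$ for $i\le1$ and $\{x_i=t_2=0\}$ for $i\ge2$. Near $t=0$ this gives a small semistable resolution, with all components good. For positive $\lambda$, the complex $B_\lambda$ is the boundary of the product of a segment of length $\lambda_1$ and a tetrahedron of side $\lambda_2$. The complex $B_{e_1}$ is a segment. The complex $B_{e_2}$ consists of two tetrahedra glued along their boundaries.\qed
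\end{example}

\begin{construction}[The multigraded ring]\label{const:ring}
Let $\bar S$ be the closure of $S$ in a projective space, with hyperplane section at infinity $G$. Extend $f$ to $\bar f:\bar\cX\to\bar S$, with $\bar\cX$ smooth and projective and with $\bar\cX\setminus(\cX\setminus D)$ simple normal crossings. Let $G'$ be a general hypersurface section of $\bar S$ of large degree $m$, and put
\[
\bar D=D\cup\bar f^{-1}(G)\cup\bar f^{-1}(G').
\]
This is simple normal crossings by Bertini's theorem. The form $\eta=\Omega\wedge\bigwedge_j dt_j/t_j$ shows that $K_{\bar\cX}+\bar D\sim E+E_\infty+\bar f^*G'$, where $E_\infty$ is supported over $G$ and does not depend on $m$. Hence
\begin{equation}\label{eq:K}
K_{\bar\cX}+\bar D\equiv E+\Big(E_\infty+\frac m2\bar f^*G\Big)+\frac12\bar f^*G'.
\end{equation}
For $m\gg0$, every component over $G\cup G'$ has positive coefficient on the right. So $(\bar\cX,\bar D)$ is log Calabi--Yau in the sense of \cite[Def.~1.11]{GS}. No stratum cut out by good components lies in $\bar f^{-1}(G)$, so the skeleton defined by \eqref{eq:K} is $B$.

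Choose a monoid $P\subset N_1(\bar\cX)$ containing the effective classes, as in \cite[Basic Setup~1.6]{GS}. Let $\Lambda=\CC[\![P]\!]$, with maximal ideal $\fm$ and monomials $z^A$. Put
\[
R=\bigoplus_{p\in B(\ZZ)}\Lambda\vartheta_p,\qquad
\vartheta_{p_1}\vartheta_{p_2}=\sum_{q,A}N^A_{p_1p_2q}(\bar\cX)\,z^A\vartheta_q,
\]
where $N^A_{p_1p_2q}$ are the punctured invariants of \cite{GS}. By Lemma~\ref{lem:ring} below, $R$ is a $\Lambda$-algebra graded by $\deg$. We define
\[
\check\cX=\Proj R^{(\one)}.
\]
\end{construction}

\begin{construction}[One-parameter degenerations]\label{const:slice}
Let $\lambda\in\NN^r$ be primitive. Let $S'\to S$ be an iterated blow-up of strata having a toric boundary divisor $\Delta_\lambda$ along which $t_j$ vanishes to order $\lambda_j$. Let $\bar\cX'\to\bar\cX$ be an iterated blow-up of strata such that $f$ lifts to $f':\cX'\to S'$. Then $f'$ is log smooth.

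Let $C\subset S'$ be a smooth affine curve, disjoint from the preimage of $G'$, that meets the boundary only at a point $s$ of the open stratum of $\Delta_\lambda$, and does so transversally. Then
\[
\cX_\lambda=(f')^{-1}(C)\longrightarrow C
\]
is a simple normal crossings degeneration of Calabi--Yau manifolds. It has an intrinsic mirror by \cite[Constr.~1.23]{GS}.
\end{construction}

For $\lambda\in\ZZ^r$ and line bundles $L_1,\dots,L_r$ we write $L_\lambda=\bigotimes L_j^{\lambda_j}$.

\begin{theorem}\label{thm:main}
The scheme $\check\cX$ is flat and projective over $\Lambda$. It carries globally generated line bundles $L_1,\dots,L_r$ with the following properties.
\begin{enumerate}
\item For positive $\lambda\in\ZZ^r$, the bundle $L_\lambda$ is ample and has no higher cohomology, and $H^0(\check\cX,L_\lambda)=R_\lambda$. These statements persist on every fibre.
\item For primitive $\lambda\in\NN^r$, the ring $R^{(\lambda)}$ is the intrinsic mirror ring of $\cX_\lambda\to C$, with curve classes pushed forward to $\bar\cX$. That is, the skeleton of $\cX_\lambda$ is $\deg^{-1}(\RR_{\ge0}\lambda)$, and for integral points $p_1,p_2,q$ of it,
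\begin{equation}\label{eq:compare}
N^A_{p_1p_2q}(\bar\cX)=\sum_{A''\mapsto A}N^{A''}_{p_1p_2q}(\cX_\lambda).
\end{equation}
\item If $\lambda$ is primitive and positive, the polarized intrinsic mirror of $\cX_\lambda$ is $(\check\cX,L_\lambda)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that the divisor classes on the general fibre of $\cX_\lambda$ are rationally spanned by restrictions from $\cX$. Then $A''$ is determined by its image $A$ and by its degrees on the components of the special fibre. Those degrees are fixed by \eqref{eq:degree} below. So the sum in \eqref{eq:compare} has at most one non-zero term, and pushing forward curve classes loses nothing.
\end{remark}

\subsection{Monodromy and the Picard number}

Let $X$ be a smooth fibre near $s_0$, and let $Q$ be the intersection form on $H^n(X)$. The monodromy around each $\Delta_j$ is unipotent. Write $N_j$ for its logarithm, and $N_\lambda=\sum\lambda_jN_j$. Let $W$ be the weight filtration of $N_\lambda$ for positive $\lambda$, and let $a\in H^n(X,\CC)$ be the limit of $\Omega$ at $s_0$.

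If $f$ is maximal, a cone of $B$ of dimension $n+r$ corresponds to a point of $\cX$, and so to a vanishing $n$-torus $\gamma\subset X$. We will see that $\int_\gamma a\ne0$, and we scale $\Omega$ so that $\int_\gamma a=1$. The polynomial $Q(a,N_\lambda^n\bar a)$ is then the classical Yukawa coupling. The space $\Gr^W_{2n}H^n(X,\RR)$ is one-dimensional, and we let $e$ be a generator.

\begin{theorem}\label{thm:yukawa}
Suppose that $f$ is maximal. On every geometric fibre $\check X$ of $\check\cX$,
\[
(L_\lambda^n)=\pm\,Q(a,N_\lambda^n\bar a)\qquad\text{for all }\lambda\in\ZZ^r,
\]
with a sign independent of $\lambda$. If $L_\mu$ is numerically trivial on $\check X$, then $N_\mu e=0$ in $\Gr^W_{2n-2}$. Hence
\[
\rho(\check X)\ge\dim\langle N_1e,\dots,N_re\rangle .
\]
\end{theorem}

Now consider an arbitrary smooth projective family of Calabi--Yau $n$-folds over $S\setminus\Delta$, with unipotent monodromy. We call $s_0$ a \emph{large complex structure limit} if $r=h^{n-1,1}(X)$, if $N_\lambda^n\neq0$ for positive $\lambda$, and if $N_1e,\dots,N_re$ are linearly independent. A maximally unipotent boundary point of the full moduli space in the sense of \cite{Mo} has these properties, by the duality between $\Gr^W_2$ and $\Gr^W_{2n-2}$.

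\begin{corollary}\label{cor:lcsl}
Let $s_0$ be a large complex structure limit. After an alteration of $S$, there are finitely many points over $s_0$ at which the family has a maximal semistable model, and whose monodromy cones cover $\sum\RR_{\ge0}N_j$. At each of these points, every geometric fibre $\check X$ of the intrinsic mirror satisfies $\rho(\check X)\ge h^{n-1,1}(X)$.
\end{corollary}

\subsection{Faces of the monodromy cone}

Let $\lambda\in\NN^r$ be primitive, with support $J\subsetneq\{1,\dots,r\}$. By Theorem~\ref{thm:main}, $\check\cF=\Proj R^{(\lambda)}$ is the intrinsic mirror of $\cX_\lambda$. Its relative dimension is $\dim B_\lambda$.

Let $B_J$ be the subcomplex of $B$ with degrees supported in $J$. The components of the closed fibre of $\check\cF$ correspond to the maximal cones $\tau$ of $B_J$ that meet $B_\lambda$. Write $U_\tau$ for the open torus of such a component. The link $\Lk\tau$ of $\tau$ in $B$ has degrees supported off $J$. Let $\check Z_\tau$ be $\Proj$ of the diagonal subring of its face ring, which is defined in \S\ref{sec:review}.

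\begin{theorem}\label{thm:faces}
There is a surjective morphism $\pi:\check\cX\to\check\cF$, and $L_\lambda$ is the pull-back of an ample line bundle. The morphism $\pi$ is flat over a neighbourhood of each $U_\tau$, and $\pi^{-1}(U_\tau)\cong U_\tau\times\check Z_\tau$. If $\dim B_\lambda=n$, then $\pi$ is an isomorphism over a neighbourhood of each $U_\tau$.
\end{theorem}

Suppose that $r\ge2$, that $n\geq2$, and that exactly two components of $D$ lie over $\Delta_1$. Suppose that both are good and that their intersection $\cZ$ is non-empty and connected. We then say that $f$ has a \emph{Tyurin degeneration along $\Delta_1$}. In this case $\cZ\to\Delta_1$ is a semistable degeneration of Calabi--Yau $(n-1)$-folds, and so has a mirror $\check\cZ$.

\begin{corollary}\label{cor:dht}
Suppose that $f$ is maximal and has a Tyurin degeneration along $\Delta_1$. Then $\cZ\to\Delta_1$ is maximal, and $L_1$ defines a surjective morphism $\check\cX\to\PP^1_\Lambda$. Its generic fibre and the generic fibre of $\check\cZ$, together with the line bundles $L_2,\dots,L_r$, are flat deformations of the same projective scheme. In particular, the intersection form of $L_2,\dots,L_r$ on the generic fibre is the Yukawa coupling of $\cZ$.
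\end{corollary}

\begin{example}
In Example~\ref{ex1}, the bundles $L_1$ and $L_2$ embed the closed fibre of $\check\cX$ as the toric boundary of $\PP^1\times\PP^3$. By flatness, $\check\cX$ is a hypersurface
\[
g_0y_0^2+g_1y_0y_1+g_2y_1^2=0
\]
with quartics $g_0,g_1,g_2$. So $(L_\lambda^3)=12\lambda_1\lambda_2^2+2\lambda_2^3$. Along $\Delta_1$ there is a Tyurin degeneration whose double locus is a quartic surface. The mirror fibration is the projection to $\PP^1$.

The degeneration $\cX_{e_2}$ is maximal. The ring $R^{(e_2)}$ is the whole section ring of $L_2$: it injects into that ring modulo $\fm$, and both have rank $\binom{k+3}{3}+\binom{k-1}{3}$ in degree $k\ge1$. So the intrinsic mirror of $\cX_{e_2}$ is the double solid $w^2=g_1^2-4g_0g_2$. It is singular along $w=g_0=g_1=g_2=0$ for all values of the parameters. Degenerating $t_1$ as well replaces it by the modification $\check\cX$.\qed
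\end{example}

\section{Preliminaries and review}\label{sec:review}

\subsection{The mirror algebra}

The \emph{face ring} $\CC[B]$ has basis $\vartheta_p$ for $p\in B(\ZZ)$. The product $\vartheta_{p_1}\vartheta_{p_2}$ is the sum of $\vartheta_{p_1+p_2}$ over the minimal cones containing both points, with the addition performed in each cone. In particular,
\begin{equation}\label{eq:face}
\vartheta_p\vartheta_{p'}=\vartheta_{p+p'}\qquad\text{if } p\in\Int\sigma\text{ and }p'\in\sigma.
\end{equation}

\begin{theorem}[{\cite[Thm.~1.15, Props.~1.16 and 1.19]{GS}}]\label{thm:GS}
Let $(Y,D_Y)$ be a simple normal crossings pair. Assume that $Y$ is projective, or projective and log smooth over a non-complete pointed curve. Fix an effective $\QQ$-divisor supported on $D_Y$ and numerically equivalent to $K_Y+D_Y$, and let $B$ be its skeleton.

Modulo any monomial ideal of finite colength, the numbers $N^A_{p_1p_2q}(Y)$ define a commutative associative algebra with unit $\vartheta_0$. Modulo $\fm$ this algebra is $\CC[B]$. If there is a punctured map of class $A$ with contact orders $p_1,p_2,-q$, then for every divisor $F$ supported on $D_Y$,
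\begin{equation}\label{eq:degree}
A\cdot F=\langle p_1,F\rangle+\langle p_2,F\rangle-\langle q,F\rangle .
\end{equation}
\end{theorem}

We also need the definition of these numbers from \cite[\S3]{GS}. Choose any point $x$ in the open stratum of $q$; the result does not depend on this choice. There is a moduli space $\mathscr M(Y,\beta,x)$ of genus zero punctured maps $g$ of class $A$. These have contact orders $p_1,p_2,-q$, and the last point $x_\out$ is constrained logarithmically to map to $x$.

This space maps to a stack $\mathfrak M^{\mathrm{ev}}(\beta,x)$ that depends only on the Artin fan of $Y$. The relative obstruction theory is given by the cohomology of $g^*T_Y^{\log}(-x_\out)$. The number $N^A_{p_1p_2q}(Y)$ is the degree of the virtual class if the virtual dimension $A\cdot c_1(T^{\log}_Y)$ is zero. Otherwise it is zero.

\begin{theorem}[{\cite[Cor.~1.6 and \S10]{Jo}}]\label{thm:Johnston}
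Let $Y'\to Y$ be an iterated blow-up of strata of a projective pair as in Theorem~\ref{thm:GS}. Then
\[
N^A_{p_1p_2q}(Y)=\sum_{A'\mapsto A}N^{A'}_{p_1p_2q}(Y').
\]
\end{theorem}

\subsection{The skeleton}

For a degeneration over a curve, the degree one slice of the skeleton is the essential skeleton \cite{MN}. We use the following fact about it.

\begin{theorem}[{\cite[\S4.1]{NX}}]\label{thm:NX}
The essential skeleton of a degeneration of connected projective manifolds with trivial canonical bundle is a pseudo-manifold with boundary. That is, it has pure dimension, each cell of codimension one lies in at most two maximal cells, and any two maximal cells are joined by a chain of maximal cells meeting in codimension one.
\end{theorem}

These properties pass from a subdivision to the complex that it subdivides. The next lemma ensures that nothing in $B$ is lost as one approaches $s_0$.

\begin{lemma}\label{lem:full}
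Every cone of $B$, including the zero cone, is a face of a full cone of $B$.
\end{lemma}

\begin{proof}
The divisor $E\sim K_\cX+D$ is vertical. Over each prime divisor of $S$ there is a prime divisor not contained in $E$. So $E$ is very exceptional over $S$. By \cite[Thm.~1.8]{Bi}, a $(K_\cX+D)$-minimal model program over $S$ contracts $E$ and ends with a dlt pair $(\cX^m,D^m)$. Here $D^m$ is the pull-back of $\Delta$, and $\eta$ generates $\omega_{\cX^m}(D^m)$.

Log discrepancies therefore satisfy
\[
A_{\cX^m,D^m}(v)=A_{\cX,D}(v)+v(E).
\]
Regard points of $B$ as monomial valuations. The formula shows that $B$ is the set of log canonical places of $(\cX^m,D^m)$. This is also the set of monomial valuations at the strata of $D^m$.

Let $\tau$ be a cone of $B$ and let $v\in\Int\tau$, with $\deg v$ of support $J$. The centre $V$ of $v$ on $\cX^m$ is a stratum, or $\cX^m$ itself. It maps onto $\Delta_J$, so it contains a point over $s_0$. For each $j\notin J$ choose a component of $D^m$ over $\Delta_j$ through that point.

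Intersecting $V$ with these components gives a stratum $V'\subset V$. The pair is simple normal crossings at the generic point of $V'$ \cite[Thm.~4.16]{Ko13}. The cone of $V'$ contains $v$, and its interior points have positive degree. Thus $v$ is a limit of points of $B$ of positive degree. Since $B$ has finitely many cones, $v$ lies in a closed full cone, and $\tau$ is a face of that cone.
\end{proof}

\section{Construction of the line bundles}\label{sec:bundles}

\begin{lemma}\label{lem:ring}
The ring $R$ is a finitely generated $\NN^r$-graded $\Lambda$-algebra. Each $R_\lambda$ is free of finite rank, and $R/\fm R=\CC[B]$. Every punctured map with contact orders $p_1,p_2,-q$, where $p_1,p_2,q\in B(\ZZ)$, is contracted by $\bar f$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:degree} to $F=\bar f^*G'$. No component of $F$ is good, so $A\cdot\bar f^*G'=0$. Since $G'$ is ample, this proves the last claim.

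Next apply \eqref{eq:degree} to the principal divisor $F=\ddiv(t_j)$, which is supported on $\bar D$. This gives $\deg q=\deg p_1+\deg p_2$. As $B_\lambda(\ZZ)$ is finite, each product involves only finitely many $q$. So the algebras of Theorem~\ref{thm:GS} pass to the limit over $\Lambda$, and the limit is graded.

By \eqref{eq:face}, $\CC[B]$ is generated by the elements $\vartheta_p$ with $p$ the sum of the ray generators of a cone. Nakayama's lemma, applied in each degree, shows that the same elements generate $R$.
\end{proof}

In particular each $R^{(\lambda)}$ is finitely generated, so $\Proj R^{(\lambda)}$ is projective over $\Lambda$.

A \emph{frame} is a tuple $u=(u_1,\dots,u_r)$ in which $u_j=\vartheta_v$ for some ray generator $v$ of degree $e_j$. Write $u^\lambda=\prod u_j^{\lambda_j}\in R_\lambda$.

\begin{lemma}\label{lem:cover}
For $0\ne\lambda\in\NN^r$, the open sets $D_+(u^\lambda)$ cover $\Proj R^{(\lambda)}$.
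\end{lemma}

\begin{proof}
By properness it is enough to check this on the closed fibre. Let $p\in\Int\sigma$ be an integral point of degree $k\lambda$, with $k>0$. For each $j$ in the support of $\lambda$, the cone $\sigma$ has a ray generator $v_j$ of degree $e_j$. Choose a frame $u$ with $u_j=\vartheta_{v_j}$ for these $j$.

For $N>\max\lambda_j$, the point $p'=Np-\sum\lambda_jv_j$ lies in $\Int\sigma$. By \eqref{eq:face}, $\vartheta_p^N=u^\lambda\vartheta_{p'}$ in $\CC[B]$. So the elements $u^\lambda$ generate the irrelevant ideal up to radical.
\end{proof}

For positive $\lambda$, the coordinate ring of $D_+(u^\lambda)$ is the degree zero part of $R[1/u^\one]$. Neither this ring nor the gluing of these open sets depends on $\lambda$. Hence
\begin{equation}\label{eq:same}
\Proj R^{(\lambda)}=\check\cX\qquad\text{for all positive }\lambda .
\end{equation}
These coordinate rings are direct summands of localizations of a free $\Lambda$-module. So $\check\cX$ is flat over $\Lambda$.

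A $\ZZ^r$-graded $R$-module $M$ defines a sheaf on $\check\cX$, with sections $M[1/u^\one]_0$ over the open set given by $u$. This construction is exact. Let $L_\lambda$ be the sheaf defined by the shifted module $R(\lambda)$. On the open set given by $u$ it is free with generator $u^\lambda$.

It follows that $L_\lambda\otimes L_\mu=L_{\lambda+\mu}$, and that $L_j:=L_{e_j}$ is generated by $R_{e_j}$. For positive $\lambda$, the bundle $L_\lambda$ is $\cO(1)$ under \eqref{eq:same}, and so is ample.

\begin{lemma}\label{lem:cohomology}
Let $\check X_0$ be the closed fibre of $\check\cX$, and let $\lambda\in\ZZ^r$ be positive. Then $H^0(\check X_0,L_\lambda)=\CC[B]_\lambda$, and $H^i(\check X_0,L_\lambda)=0$ for $i>0$.
\end{lemma}

\begin{proof}
We prove the same statement for the face ring of every subcomplex $B'\subset B$, by induction on the number of cones. Let $\sigma$ be a maximal cone of $B'$ and put $B''=B'\setminus\Int\sigma$. There is an exact sequence
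\[
0\to I_\sigma\to\CC[B']\to\CC[B'']\to0,
\]
where $I_\sigma$ is spanned by the $\vartheta_p$ with $p\in\Int\sigma$. By \eqref{eq:face}, $I_\sigma$ is free of rank one over the polynomial ring $\CC[\sigma]$.

If $\sigma$ is not full, then $I_\sigma$ defines the zero sheaf and has no elements of degree $\lambda$. If $\sigma$ is full, then $I_\sigma(\lambda)$ defines the sheaf
\[
\boxtimes_j\,\cO(\lambda_j-k_j-1)\qquad\text{on}\qquad\prod_j\PP^{k_j}.
\]
Since $\lambda_j\ge1$, this sheaf has no higher cohomology, and its global sections are $(I_\sigma)_\lambda$. The long exact sequence completes the induction.
\end{proof}

Cohomology and base change, together with Nakayama's lemma, now gives Theorem~\ref{thm:main}(1). Counting interior lattice points of cells gives, on every fibre,
\begin{equation}\label{eq:hilbert}
\chi(L_\lambda)=\sum_{\sigma\text{ full}}\ \prod_{j=1}^r\binom{\lambda_j-1}{k_j}.
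\end{equation}
Both sides are polynomials in $\lambda$, so this holds for all $\lambda\in\ZZ^r$.

\section{Restriction to one-parameter degenerations}\label{sec:slices}

We prove Theorem~\ref{thm:main}(2). Part (3) then follows from \eqref{eq:same}. We use the notation of Construction~\ref{const:slice}, and let $J$ be the support of $\lambda$.

\medskip\noindent\textbf{Step 1. The cone complex of $\cX_\lambda$.}
The inclusion $C\to S'$ is strict, and hence so is $\cX_\lambda\to\cX'$. The non-zero cones of $\cX_\lambda$ therefore correspond to the connected components of the sets $Z'\cap(f')^{-1}(s)$. Here $Z'$ runs over the open strata of $\cX'$ whose cones $\tau'$ map onto $\RR_{\ge0}\lambda$. We claim that each of these sets is non-empty and connected.

Let $\sigma$ be the cone of $\cX$ whose interior contains $\Int\tau'$, and let $Z$ be its open stratum. Write $M_\sigma$ and $M_{\tau'}$ for the lattices spanned by these cones. Then $Z'\to Z$ is a torsor under the torus with cocharacter lattice $M_\sigma/M_{\tau'}$. Likewise, the open stratum of $\Delta_\lambda$ is a torsor over the open stratum of $\Delta_J$, under the torus with cocharacter lattice $\ZZ^J/\ZZ\lambda$.

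The map $f'$ is equivariant for the homomorphism induced by
\[
\deg:M_\sigma/M_{\tau'}\longrightarrow\ZZ^J/\ZZ\lambda .
\]
This map of lattices is surjective, because $\sigma$ has a ray generator of degree $e_j$ for each $j\in J$. So the homomorphism of tori is surjective with connected kernel. Thus $Z'\cap(f')^{-1}(s)$ is a torsor under a torus over a fibre of $Z\to\Delta_J$. That fibre is a dense open subset of a smooth fibre of the closure of $Z$, which is connected by Basic Setup~\ref{setup1}. This proves the claim.

So the cone complex of $\cX_\lambda$ is the subcomplex of that of $\cX'$ lying over $\RR_{\ge0}\lambda$, with the same lattices. In particular, the Artin fan of $\cX_\lambda$ is open in that of $\bar\cX'$. Since $\lambda$ is primitive, a point has degree $k$ for $\cX_\lambda\to C$ exactly when its image under $\deg$ is $k\lambda$.

\medskip\noindent\textbf{Step 2. The skeleton of $\cX_\lambda$.}
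The relative log canonical divisor of $\cX_\lambda\to C$ is the pull-back of $E$. Its coefficient on the component with ray generator $v$ is $\langle v,E\rangle$. This is non-negative, and it is zero exactly when $v\in B$.

By Lemma~\ref{lem:full}, $B_\lambda$ is non-empty, so the value zero occurs. The components of least weight, which define the skeleton in \cite[\S1.2]{GS}, are therefore those with $v\in B$. Hence the skeleton of $\cX_\lambda$ is $\deg^{-1}(\RR_{\ge0}\lambda)$.

\medskip\noindent\textbf{Step 3. The moduli spaces.}
Let $p_1,p_2,q$ be integral points of this skeleton. Both sides of \eqref{eq:compare} vanish unless $\deg q=\deg p_1+\deg p_2$, so we assume this. If $q=0$, then $p_1=p_2=0$ and the claim is the unit property. Assume $q\ne0$. By Step~1, we may choose the constraint point $x$ in the open stratum of $q$ in $\bar\cX'$ to lie over $s$.

Let $g$ be a punctured map in $\mathscr M(\bar\cX',\beta,x)$. By Lemma~\ref{lem:ring}, whose proof applies equally to $\bar\cX'$, the map $g$ is contracted in $\bar S$. So its image lies in $\cX'$.

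Let $F$ be the pull-back to $\cX'$ of a boundary divisor of $S'$. Then $\langle p,F\rangle$ is a linear function of $\deg p$ along the ray $\RR_{\ge0}\lambda$. By \eqref{eq:degree}, $g$ has degree zero on $F$. Some combination of boundary divisors of $S'$ is ample over $S$, so $f'\circ g$ is constant.

Now take a family of such maps, over an arbitrary base. Its composition with $f'$ lands in an affine neighbourhood of $s$, so it factors through the base of the family. Since $x_\out$ maps to $x$, this composition is the constant map to $s$. Hence the family factors through $\cX_\lambda$. By strictness it is a family of punctured maps to $\cX_\lambda$. So for a class $A'$ on $\bar\cX'$,
\begin{equation}\label{eq:moduli}
\mathscr M(\bar\cX',\beta,x)=\coprod_{A''\mapsto A'}\mathscr M(\cX_\lambda,\beta'',x),
\end{equation}
where $\beta''$ has the same contact orders as $\beta$ and has class $A''$.

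\medskip\noindent\textbf{Step 4. The virtual classes.}
By Step~1, the stack $\mathfrak M^{\mathrm{ev}}(\beta'',x)$ for $\cX_\lambda$ is an open substack of the one for $\bar\cX'$. Since $f'$ is log smooth, there is an exact sequence
\[
0\to T^{\log}_{\cX_\lambda}\to T^{\log}_{\cX'}|_{\cX_\lambda}\to
(f')^*\big(T^{\log}_{S'}|_C/T^{\log}_C\big)\to0 .
\]
The last term pulls back to $\cO^{r-1}$ on the universal curve, and $\cO(-x_\out)$ has no cohomology on a curve of genus zero. So the natural map between the two obstruction theories is a quasi-isomorphism.

Thus \eqref{eq:moduli} identifies the virtual dimensions and the virtual classes. This gives
\[
N^{A'}_{p_1p_2q}(\bar\cX')=\sum_{A''\mapsto A'}N^{A''}_{p_1p_2q}(\cX_\lambda).
\]
Summing over $A'\mapsto A$ and applying Theorem~\ref{thm:Johnston} proves \eqref{eq:compare}.\qed

\section{Intersection numbers and monodromy}\label{sec:intersection}

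We use the following standard Hodge theory. The sheaf $f_*\omega_{\cX/S}$ is the canonical extension of the Hodge bundle $F^n$ \cite[Thm.~2.6]{Ko86}. So
\[
\Omega_t=\exp\Big(\sum_j\frac{\log t_j}{2\pi i}N_j\Big)a(t),
\]
with $a(t)$ holomorphic at $s_0$ and $a=a(s_0)\neq0$. The filtration $W$ does not depend on the positive vector $\lambda$, and each $N_j$ lowers it by two \cite{CK}. The limit mixed Hodge structure on primitive cohomology is polarized by $N_\lambda$ \cite{Sch}. The space $\Gr^W_{2n}$ has type $(n,n)$, so if it is non-zero then it is spanned by the class of $a$.

Let $\sigma$ be a cone of $B$ of dimension $n+r$. Write $c_\sigma\ne0$ for the residue of $\eta$ at the corresponding point of $\cX$, which is defined up to sign. Put
\[
\vol_\sigma(\lambda)=\prod_j\frac{\lambda_j^{k_j}}{k_j!}.
\]
This is the lattice volume of $\sigma\cap B_\lambda$. The following computation is the several-parameter form of the one in \cite{BJ}.

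\begin{lemma}\label{lem:volume}
For positive $\lambda\in\RR^r$,
\[
|Q(a,N_\lambda^n\bar a)|=(2\pi)^{2n}\,n!\sum_{\dim\sigma=n+r}|c_\sigma|^2\vol_\sigma(\lambda).
\]
In particular, $f$ is maximal if and only if $N_\lambda^n\ne0$.
\end{lemma}

\begin{proof}
Put $t_j=e^{-\ell\lambda_j}$ and let $\ell\to\infty$. We compute the coefficient of $\ell^n$ in $|\int_{X_t}\Omega\wedge\bar\Omega|$ in two ways.

First, $\int\Omega\wedge\bar\Omega=Q\big(\exp(i\ell N_\lambda/\pi)a(t),\overline{a(t)}\big)$, and $N_\lambda^{n+1}=0$. So the coefficient is $|Q(a,N_\lambda^n\bar a)|/(\pi^nn!)$.

Second, cover the fibre over $s_0$ by finitely many semistable charts, and use a partition of unity. We arrange that each zero-dimensional stratum is the centre of one chart and lies in no other. In a chart we have $t_j=\prod_{i\in I_j}x_i$, with further coordinates $y_l$, and
\[
\Omega=h\cdot{\bigwedge}'\,\frac{dx_i}{x_i}\wedge\bigwedge_l dy_l .
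\]
Here the prime omits one index from each $I_j$, and $h$ is a unit times $\prod x_i^{a_i}$.

In the coordinates $-\log|x_i|$, the fibre $X_t$ lies over a product of simplices of size comparable to $\ell$. If there is a coordinate $y_l$, this product has dimension less than $n$. If some $a_i>0$, the integrand decays exponentially in $-\log|x_i|$. In both cases the chart contributes $O(\ell^{n-1})$.

The remaining charts are centred at the points given by the cones $\sigma$ of $B$ of dimension $n+r$. In such a chart, $|h|^2=|c_\sigma|^2+O(\max|x_i|)$. For each coordinate we have $|d\log x\wedge d\log\bar x|=2\,|d\log|x|\wedge d\arg x|$. So the chart contributes
\[
(4\pi\ell)^n|c_\sigma|^2\vol_\sigma(\lambda)+O(\ell^{n-1}).
\]
Comparing coefficients gives the formula.

Finally, $N_\lambda^n\ne0$ if and only if $\Gr^W_{2n}\ne0$. In that case $a$ spans $\Gr^W_{2n}$, and so $Q(a,N_\lambda^n\bar a)\ne0$.
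\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:yukawa}]
We first show that all the $|c_\sigma|$ are equal. By Theorem~\ref{thm:main}(2), $B_\one$ has a subdivision that is the essential skeleton of $\cX_\one$. So Theorem~\ref{thm:NX} applies to $B_\one$.

Suppose that two maximal cells meet along a cell of codimension one. That cell corresponds to a complete curve in $\cX$. The residue of $\eta$ on this curve is a one-form with simple poles exactly at the points where the curve meets a further good component. There are only two such points. So the two residues are opposite. Any two maximal cells are joined by a chain of such steps, so all $|c_\sigma|$ have a common value $c$.

The torus $\gamma$ is invariant under monodromy, and $\int_\gamma\Omega_t$ tends to $\pm(2\pi i)^nc_\sigma$. Hence $\int_\gamma a\ne0$, and our normalization gives $(2\pi)^nc=1$. Lemma~\ref{lem:volume} and the leading term of \eqref{eq:hilbert} now give
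\[
|Q(a,N_\lambda^n\bar a)|=n!\sum_\sigma\vol_\sigma(\lambda)=(L_\lambda^n)
\]
for positive $\lambda$. Since $a$ is a multiple of $e$ in $\Gr^W_{2n}$, the polynomial $Q(a,N_\lambda^n\bar a)$ is a positive multiple of the real polynomial $Q(e,N_\lambda^ne)$. It does not vanish on the positive orthant, so its sign there is constant. This proves the first statement.

Now suppose that $L_\mu$ is numerically trivial on $\check X$. Fix a positive $\lambda$, and put $v=N_\mu e\in\Gr^W_{2n-2}$. By the first statement, $Q(e,N_{\lambda+k\mu}^ne)$ does not depend on $k\in\ZZ$. The coefficient of $k$ gives
\[
Q(e,N_\lambda^{n-1}v)=0.
\]
The pairing of $\Gr^W_{2n}$ with $\Gr^W_0$ is perfect, so $N_\lambda^{n-1}v=0$. For $n=1$ this says that $v=0$.

For $n\ge2$ it says that the real class $v$, of type $(n-1,n-1)$, is primitive for $N_\lambda$. The coefficient of $k^2$ gives $Q(v,N_\lambda^{n-2}v)=0$. This form is definite on such classes, so $v=0$.

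Thus the kernel of $\QQ^r\to N^1(\check X)_\QQ$ is contained in the kernel of $\mu\mapsto N_\mu e$. This gives the bound on $\rho(\check X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lcsl}]
We use semistable reduction over a base of any dimension \cite[Thm.~2.7]{ALT}, combined with Kawamata's covering trick as in \cite{AK}. It gives a smooth alteration $\tilde S\to S$ and a simple normal crossings divisor $\tilde\Delta$ containing the preimage of $\Delta$. It also gives a projective semistable family over $(\tilde S,\tilde\Delta)$ that agrees with the pulled back family away from $\tilde\Delta$.

Let $w$ be a monomial valuation at $s_0$ whose weights $w(t_j)$ are positive and rationally independent. Extend $w$ to $\tilde S$. Near its centre, each $t_j$ is a unit times a monomial $\prod_k\tilde t_k^{\,m_{jk}}$ in the equations of $\tilde\Delta$. By rational independence, $r$ components of $\tilde\Delta$ pass through the centre, and the matrix $(m_{jk})$ is invertible.

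So the centre is a zero-dimensional stratum $\tilde s_0$ over $s_0$. Its monodromy logarithms are $\tilde N_k=\sum_jm_{jk}N_j$, and its monodromy cone contains $\sum_j w(t_j)N_j$. There are finitely many such points $\tilde s_0$, and the weight vectors considered are dense in the orthant. Hence these cones cover $\sum\RR_{\ge0}N_j$.

Each $t_j$ vanishes at $\tilde s_0$. So a positive combination of the $\tilde N_k$ is a positive combination of the $N_j$, and the weight filtration is unchanged. By Lemma~\ref{lem:volume}, the family is maximal at $\tilde s_0$. The vectors $\tilde N_ke$ are independent because $(m_{jk})$ is invertible. Now apply Theorem~\ref{thm:yukawa}.
\end{proof}

\section{Fibrations and contractions}\label{sec:faces}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
By Lemma~\ref{lem:cover}, $\check\cF$ is covered by the open sets $D_+(u^\lambda)$. On them, $\cO(1)$ is free with generator $u^\lambda$. The ring maps
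\[
R^{(\lambda)}[1/u^\lambda]_0\longrightarrow R[1/u^\one]_0
\]
glue to a morphism $\pi$, and $\pi^*\cO(1)=L_\lambda$.

To see that $\pi$ is surjective, consider the map $R_{k\lambda}\to\prod_uR[1/u^\one]_{k\lambda}$. By Lemma~\ref{lem:full}, every point of $B_{k\lambda}(\ZZ)$ lies in a full cone. So this map is injective modulo $\fm$, as one sees by restricting to the polynomial rings of the full cones. Its target is flat over $\Lambda$, so it is injective modulo every power of $\fm$, and hence injective. Thus $\pi$ is dominant. Being proper, it is surjective.

Let $\tau$ be a maximal cone of $B_J$ meeting $B_\lambda$. Choose an integral point $p\in\Int\tau$ whose degree is a multiple of $\lambda$. Then $U_\tau=D_+(\vartheta_p)$ in the closed fibre of $\check\cF$.

Inverting $\vartheta_p$ in $\CC[B]$ kills the basis elements that lie in no cone containing $\tau$. It replaces each cone $\sigma\supset\tau$ by $\sigma+\RR\tau$. Since $\sigma$ is a standard cone, this is canonically the product of $\RR\tau$ with the face of $\sigma$ complementary to $\tau$. So there is an isomorphism of graded rings
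\[
\CC[B][1/\vartheta_p]\cong\CC[M_\tau]\otimes\CC[\Lk\tau],
\]
where $M_\tau$ is the lattice spanned by $\tau$. The degrees of the first factor are supported on $J$. By maximality of $\tau$, those of the second are supported off $J$.

Passing to degree zero on each chart gives $\pi^{-1}(U_\tau)\cong U_\tau\times\check Z_\tau$. In particular, the map of closed fibres is flat over $U_\tau$. Both $\check\cX$ and $\check\cF$ are flat over $\Lambda$. By the fibrewise criterion, $\pi$ is flat along $\pi^{-1}(U_\tau)$. Since $\pi$ is proper, it is flat over a neighbourhood of $U_\tau$.

Finally, suppose that $\dim B_\lambda=n$. By Theorem~\ref{thm:NX}, applied to $\cX_\lambda$, each $\tau$ has dimension $n+|J|$. Its stratum is then finite over $\Delta_J$, with connected reduced fibres, and so is isomorphic to $\Delta_J$. Hence $\tau$ is contained in exactly one full cone of $\cX$, and that cone has one ray of degree $e_j$ for each $j\notin J$. By Lemma~\ref{lem:full} this cone lies in $B$.

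So $\Lk\tau$ is a single orthant, and $\check Z_\tau$ is a reduced point. Near $U_\tau$, the morphism $\pi$ is then finite and flat of degree one, and hence an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dht}]
Take $\lambda=e_1$. The complex $B_{\{1\}}$ is a single two-dimensional standard cone $\tau$. So $R^{(e_1)}$ is a polynomial ring in two variables modulo $\fm$. By Nakayama's lemma and a comparison of ranks, it is a polynomial ring in two variables over $\Lambda$. Thus $\check\cF=\PP^1_\Lambda$.

The residue of $\Omega$ along $\cZ$ is a relative volume form with divisor $E|_\cZ$. By Lemma~\ref{lem:full}, $\tau$ lies in a full cone of $B$. So for each $j\ge2$, this form is non-zero along some component of $\cZ$ over $\Delta_j$. It therefore generates the direct image of $\omega_{\cZ/\Delta_1}$, and the skeleton of $\cZ\to\Delta_1$ is $\Lk\tau$.

By Theorem~\ref{thm:NX}, $B_\one$ has pure dimension $n$. So $\tau$ lies in a cone of dimension $n+r$, and $\cZ\to\Delta_1$ is maximal.

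By Lemma~\ref{lem:ring}, the closed fibre of $\check\cZ$ is $\check Z_\tau$. By Theorem~\ref{thm:faces}, $\pi$ is flat near $U_\tau$, with fibre $\check Z_\tau$ at each point of $U_\tau$. In both cases, $L_j$ for $j\ge2$ restricts to the sheaf defined by $\CC[\Lk\tau](e_j)$. Intersection numbers are constant in flat families, so the last statement follows from Theorem~\ref{thm:yukawa} applied to $\cZ$.
\end{proof}

\section{Remarks on the Picard number}

Classical mirror symmetry predicts equality in Corollary~\ref{cor:lcsl} for the generic fibre. Our argument produces line bundles on the mirror from degenerations of $X$. Equality would require the converse: every line bundle on $\check X$ should come from a degeneration of $X$. This seems to need a description of $\check\cX$ along the strata of codimension two and three of its closed fibre, and we have not proved such a description.

Our statements concern Cartier divisors on the mirror itself, so they do not depend on its singularities. If the generic fibre is a variety, they pass by pull-back to any projective resolution of it. Such a resolution then has second Betti number at least $h^{n-1,1}(X)$. It also carries globally generated line bundles whose intersection form is the Yukawa coupling of $X$. For the structure of the mirror in codimension one see \cite{GS22}. For singularity results on the related non-archimedean mirror see \cite{KWY}.

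\end{document}
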